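\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill$\Box$\medskip}
\newcommand{\bremark}{\medskip\noindent{\bf Remark: }}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\Span}{\mathrm{span}}
\newcommand{\MEP}{\mathrm{MEP}}
\newcommand{\GAP}{\mathrm{GAP}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title{A short proof that the Maurey extension property
characterizes Banach spaces of type 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Banach space such that all operators from its subspaces into
spaces of cotype 2 extend to $X$. We give a short proof of the theorem of
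Casazza and Nielsen that $B(\ell_\infty,X^*)=\Pi_2(\ell_\infty,X^*)$, and
that $X$ is of type 2 if it has the Gaussian average property. Both
assertions are read off from one inequality, whose proof uses no
non-elementary result except Dvoretzky's theorem.

Applied to a random subset of an orthogonal system of vectors and
functionals, and combined with Pisier's K-convexity theorem, the same
inequality shows that $X$ is of type 2 without any further assumption.
\end{abstract}

\section*{Introduction}

A theorem of Maurey \cite{M} from 1974 says that an operator from a
subspace of a type 2 space into a cotype 2 space always extends to the
whole space. The Maurey extension problem asks whether this property,
abbreviated $\MEP$, conversely forces type 2. By work of Milman and Pisier
\cite{MiP} it forces weak type 2. Casazza and Nielsen
\cite[Theorems 2.3 and 2.4]{CN2} showed that if $X$ has $\MEP$, then all
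operators from $\ell_\infty$ to $X^*$ are 2-summing. They deduced that $X$
is of type 2 if it also has the Gaussian average property $\GAP$, and hence
if it has the Gordon--Lewis property $\GL_2$ or embeds into a Banach
lattice of finite cotype. We know of no other proof of their theorem.

This paper gives a simpler proof. We keep their idea of extending an
operator from a graph, but dispense with most of what surrounds it. In
\cite{CN2} a uniform extension constant on all of $X$ is obtained by an
induction involving Auerbach bases and codimension estimates, and it is
transferred to $X\oplus L_2$ by finite representability and weak$^*$
compactness. Here we discard a finite dimensional piece of $X$ and place
the graph in what remains. The lattice computation and case distinction in
$L_1\oplus L_2$ are replaced by the expectation of one triangle inequality,
\eqref{eq:point} below. No factorization theorem or duality of operator
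ideals is used.

The resulting inequality also makes the assumptions $\GAP$ and $\GL_2$
unnecessary. One more short argument, followed by the standard duality
between type and cotype, shows that {\em every} space with $\MEP$ is of
type 2. This answers the Maurey extension problem; we have not found the
result in the literature.

Section 1 contains the basic inequality and two elementary lemmas. In
Section 2 we derive first the theorem of Casazza and Nielsen and then the
general result. For the former, only Lemma \ref{lem:unif} and Proposition
\ref{prop:key} are needed.

\section*{Acknowledgement}

The graph, the weights and the maximum of an $\ell_1$-norm and a small
Euclidean norm in Proposition \ref{prop:key} are adapted from \cite{CN2},
where such norms are traced to a suggestion of Kalton and to spaces of
Rosenthal. Lemma \ref{lem:unif} is a gliding hump argument of the kind used
in \cite{DDS} and \cite{CN2}. Lemma \ref{lem:contr} is a case of the
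contraction principle of Ledoux and Talagrand \cite[Theorem 4.12]{LT}, with
its usual proof. Bounding an operator on a random subspace and then
extending it is a strategy from the theory of weak type 2 \cite{MiP}, and
other estimates on coordinate subspaces appear in \cite{GM}.

\setcounter{section}{-1}
\section{Notation and Preliminaries}

Banach spaces are real, subspaces are closed, and operators are bounded
and linear. We write $B_X$ for the unit ball of $X$, $B(X,Y)$ for the
operators from $X$ to $Y$, and $\Pi_p(X,Y)$ for the $p$-summing ones. The
$p$-summing norm $\pi_p(V)$ is the least $K$ such that
\[
\sum_j\|Vx_j\|^p\le K^p\sup_{f\in B_{X^*}}\sum_j|f(x_j)|^p
\]
for all finite families $(x_j)$ in $X$.

Let $(r_j)$ be independent random signs and $(g_j)$ independent standard
Gaussian variables. For a random vector $\xi$ put
$\|\xi\|_{L_2}=(\bE\|\xi\|^2)^{1/2}$. The space $X$ is of type 2,
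respectively cotype 2, if for some $K$ and all finite families $(x_j)$
\[
\Big\|\sum_jr_jx_j\Big\|_{L_2}\le K\Big(\sum_j\|x_j\|^2\Big)^{1/2},
\quad\mbox{respectively}\quad
\Big(\sum_j\|x_j\|^2\Big)^{1/2}\le K\Big\|\sum_jr_jx_j\Big\|_{L_2}.
\]
The best constant in the second inequality is $K_2(X)$. It equals 1 for
Hilbert spaces, and $K_2(\ell_1)\le\sqrt3$ by Khintchine's inequality.
Since $(g_j)$ is distributed as $(r_j|g_j|)$ and $\bE|g_j|=\sqrt{2/\pi}$,
Jensen's inequality gives
\begin{equation}\label{eq:rg}
\Big\|\sum_jr_jx_j\Big\|_{L_2}\le
\sqrt{\pi/2}\,\Big\|\sum_jg_jx_j\Big\|_{L_2}.
\end{equation}
Following \cite{CN1}, $X$ has $\GAP$ if there is a $K$ such that
$\|\sum_jg_jue_j\|_{L_2}\le K\pi_1(u^*)$ for all $n$ and all
$u\in B(\ell_2^n,X)$, where $(e_j)$ is the unit vector basis.

For every finite dimensional $E\subseteq X$ there is a subspace
$W\subseteq X$ of finite codimension with
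\begin{equation}\label{eq:mazur}
\|x\|\le2\|x+w\|\qquad\mbox{for all $x\in E$, $w\in W$}.
\end{equation}
Indeed, take the common kernel of finitely many functionals in $B_{X^*}$
which norm $E$ up to a factor 2.

We use two classical theorems. The second is needed only in the last
paragraph of the proof of Theorem \ref{thm:type}.

\medskip\noindent{\bf Dvoretzky's theorem} \cite{D}. {\em If $W$ is an
infinite dimensional Banach space and $H$ is a finite dimensional Hilbert
space, there is a $J\in B(H,W)$ with $\|a\|\le\|Ja\|\le2\|a\|$ for all
$a\in H$.}

\medskip\noindent{\bf Pisier's theorem} (\cite{P1}; see
\cite[Chapter 2]{P2} for the Gaussian form). {\em If $X$ does not contain
the spaces $\ell_1^n$ uniformly, then $X$ and $X^*$ are K-convex. In
particular there is a $K$ such that}
\begin{equation}\label{eq:K}
\Big\|\sum_{j=1}^ng_j\,\bE(g_j\xi)\Big\|_{L_2}\le K\|\xi\|_{L_2}
\qquad\mbox{for all $n$ and all $\xi\in L_2(X^*)$}.
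\end{equation}

\section{Some basic estimates}

\begin{definition}
A Banach space $X$ has $\MEP$ if each operator from a subspace of $X$ into
a Banach space of cotype 2 extends to an operator on $X$. For $M\ge1$, we
say that $X$ has $\MEP(M)$ if each operator $U$ from a finite dimensional
subspace of $X$ into a Banach space $Z$ with $K_2(Z)\le2$ has an extension
in $B(X,Z)$ of norm at most $M\|U\|$.
\end{definition}

\begin{lemma}\label{lem:unif}
If $X$ has $\MEP$, then some subspace of finite codimension in $X$ has
$\MEP(M)$ for some $M$.
\end{lemma}

\bproof
Suppose not, and put $W_0=X$. Given $W_{k-1}$ of finite codimension, choose
a finite dimensional $F_k\subseteq W_{k-1}$, a space $Z_k$ with
$K_2(Z_k)\le2$, and a norm one operator $U_k\colon F_k\to Z_k$ with no
extension to $W_{k-1}$ of norm at most $4^k$. Then choose
$W_k\subseteq W_{k-1}$ of finite codimension satisfying \eqref{eq:mazur}
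for $E=F_1+\dots+F_k$.

If $x=\sum_kx_k$ is a finite sum with $x_k\in F_k$, its partial sums have
norm at most $2\|x\|$, so $\|x_k\|\le4\|x\|$. Hence $Ux=(2^{-k}U_kx_k)_k$
defines an operator from the closed span of the $F_k$ into the cotype 2
space $(\sum_kZ_k)_2$. Let $\widetilde U$ extend $U$ to $X$. The $k$th
coordinate of $2^k\widetilde U$ extends $U_k$, so
$4^k<2^k\|\widetilde U\|$ for all $k$, which is impossible.
\eproof

The next proposition is the basic inequality. Its hypothesis concerns only
the span of the $y_j$, while the operator $A$ is defined on all of $X$.

\begin{proposition}\label{prop:key}
Let $X$ be an infinite dimensional space with $\MEP(M)$ and put $C=144M^2$.
Suppose that $y_1,\dots,y_n\in X$, $f_1,\dots,f_m\in X^*$ and $N\ge0$
satisfy
\[
\sum_i|f_i(x)|\le N\|x\|\qquad
\mbox{for all $x\in E=\Span\{y_1,\dots,y_n\}$}.
\]
Then there is an operator $A$ from $X$ to a Hilbert space with $\|A\|\le1$
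and
\begin{equation}\label{eq:key}
\sum_i\Big(\sum_jf_i(y_j)^2\Big)^{1/2}\le
CN\Big(\sum_j\|Ay_j\|^2\Big)^{1/2}.
\end{equation}
\end{proposition}

\bproof
Put $h_i=(\sum_jf_i(y_j)^2)^{1/2}$ and $h=\sum_ih_i$. We may assume that
$h>0$ and, after discarding some $f_i$ and rescaling, that all $h_i>0$ and
$N=1$. Let $Tx=(f_i(x))_{i\le m}$ and $\delta=1/(12M)$. Let $H$ and $Z$ be
$\bR^m$ with the norms
\[
\|a\|_H=\Big(h\sum_i\frac{a_i^2}{h_i}\Big)^{1/2},\qquad
\|a\|_Z=\max\{\|a\|_1,\ \delta\|a\|_H\}.
\]
By the Cauchy--Schwarz inequality, $\|a\|_1\le\|a\|_H$. Adding the squared
cotype inequalities for $\|\cdot\|_1$ and $\delta\|\cdot\|_H$ gives
$K_2(Z)^2\le3+1$.

Take $W$ as in \eqref{eq:mazur} and $J\colon H\to W$ as in Dvoretzky's
theorem. For $x\in E$ and $z=x+\delta JTx$ we have
\[
\|Tx\|_1\le\|x\|\le2\|z\|,\qquad \delta\|Tx\|_H\le\|z-x\|\le3\|z\|.
\]
Thus $z\mapsto Tx$ is a well defined operator of norm at most 3 from a
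finite dimensional subspace of $X$ into $Z$. Extend it to $S\colon X\to Z$
with $\|S\|\le3M$. Then $Tx=Sx+\delta SJTx$ on $E$, and
$\delta\|S\|\|J\|\le\frac12$, so
\begin{equation}\label{eq:point}
\|Tx\|_1\le\|Sx\|_H+\tfrac12\|Tx\|_H\qquad\mbox{for all $x\in E$}.
\end{equation}
For $x=\sum_jg_jy_j$, the $i$th coordinate of $Tx$ is a centered Gaussian
variable of variance $h_i^2$. Hence $\bE\|Tx\|_1=\sqrt{2/\pi}\,h\ge\frac34h$
and $\bE\|Tx\|_H^2=h^2$. Taking expectations in \eqref{eq:point} we get
\[
\tfrac34h\le\Big(\sum_j\|Sy_j\|_H^2\Big)^{1/2}+\tfrac12h.
\]
As an operator into $H$, $S$ has norm at most $3M/\delta=36M^2$. Therefore
$A=S/(36M^2)\colon X\to H$ is as required.
\eproof

For the general result we also need the contraction principle, in the
following form.

\begin{lemma}\label{lem:contr}
For any Banach space $X$ and $f_1,\dots,f_n\in X^*$,
\[
\bE\sup_{x\in B_X}\sum_ir_i|f_i(x)|\le\bE\Big\|\sum_ir_if_i\Big\|.
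\]
\end{lemma}

\bproof
If $\varphi$ and $f$ are bounded real functions on $B_X$, then
\begin{align*}
\sup(\varphi+|f|)+\sup(\varphi-|f|)
&\le\sup_{x,y\in B_X}\big(\varphi(x)+\varphi(y)+|f(x)-f(y)|\big)\\
&=\sup(\varphi+f)+\sup(\varphi-f),
\end{align*}
where the equality holds by symmetry in $x$ and $y$. Conditioning on all
signs except $r_i$, we see that replacing $|f_i|$ by $f_i$ does not
decrease the expected supremum. Do this for $i=1,\dots,n$ in turn.
\eproof

\section{The main results}

Let $X$ have $\MEP$. The conclusions to be proved below hold in finite
dimensions and are preserved when a finite dimensional summand is added.
The assumption $\GAP$ passes to subspaces, directly from its definition.
By Lemma \ref{lem:unif} we may therefore assume in both proofs that $X$ is
infinite dimensional and has $\MEP(M)$. We put $C=144M^2$.

We begin with the theorem of Casazza and Nielsen.

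\begin{theorem}\label{thm:CN}
If $X$ has $\MEP$, then $B(\ell_\infty,X^*)=\Pi_2(\ell_\infty,X^*)$. If $X$
also has $\GAP$, then $X$ is of type 2.
\end{theorem}

\bproof
Whenever $\sum_i|f_i(x)|\le\|x\|$ on $X$, Proposition \ref{prop:key} gives
\begin{equation}\label{eq:conv}
\sum_i\Big(\sum_jf_i(x_j)^2\Big)^{1/2}\le C\Big(\sum_j\|x_j\|^2\Big)^{1/2}
\qquad\mbox{for all $x_1,\dots,x_n\in X$}.
\end{equation}

Let $V\colon\ell_\infty\to X^*$ have norm at most 1, and let
$a_1,\dots,a_n\in\ell_\infty$ take finitely many values. Write
$a_j=\sum_ia_{ij}1_{D_i}$ with finitely many disjoint nonempty sets $D_i$.
Then \eqref{eq:conv} applies to $f_i=V1_{D_i}$, and by the Cauchy--Schwarz
inequality
\[
\sum_j(Va_j)(x_j)=\sum_{i,j}a_{ij}f_i(x_j)\le
C\max_i\Big(\sum_ja_{ij}^2\Big)^{1/2}\Big(\sum_j\|x_j\|^2\Big)^{1/2}.
\]
As the $x_j$ are arbitrary, $\sum_j\|Va_j\|^2\le C^2\sup_k\sum_ja_j(k)^2$.
By density this holds for all $a_j\in\ell_\infty$, so $\pi_2(V)\le C$.

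Next let $u\colon\ell_2^n\to X$ be given by $ue_j=x_j$. The left side of
\eqref{eq:conv} is $\sum_i\|u^*f_i\|$, so
$\pi_1(u^*)\le C(\sum_j\|x_j\|^2)^{1/2}$. If $X$ has $\GAP$, this and
\eqref{eq:rg} give type 2.
\eproof

We now remove the extra assumption. In particular the next theorem covers
spaces with $\GL_2$, Banach lattices, and subspaces of Banach lattices of
finite cotype.

\begin{theorem}\label{thm:type}
Every Banach space with $\MEP$ is of type 2.
\end{theorem}

\bproof
Fix $x_1,\dots,x_n\in X$ with $\sum_j\|x_j\|^2\le1$. We claim that
\begin{equation}\label{eq:cot}
\sum_jx_j^*(x_j)\le3C\Big\|\sum_jg_jx_j^*\Big\|_{L_2}
\qquad\mbox{for all $x_1^*,\dots,x_n^*\in X^*$}.
\end{equation}
Let $\lambda_1,\dots,\lambda_n\ge0$ be the singular values of the matrix
$(x_i^*(x_j))$. Its trace, the left side of \eqref{eq:cot}, is at most
$\sum_i\lambda_i$. By the singular value decomposition there are orthogonal
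matrices $(p_{ik})$ and $(q_{jk})$ such that $f_i=\sum_kp_{ik}x_k^*$ and
$y_j=\sum_kq_{jk}x_k$ satisfy
\[
f_i(y_i)=\lambda_i,\qquad f_i(y_j)=0\quad\mbox{for $i\ne j$}.
\]
Since the matrices are orthogonal, $\sum_ig_if_i$ has the same distribution
as $\sum_jg_jx_j^*$, and every operator $A$ of norm at most 1 from $X$ to a
Hilbert space satisfies
\begin{equation}\label{eq:HS}
\sum_j\|Ay_j\|^2=\sum_j\|Ax_j\|^2\le1.
\end{equation}

For a choice of signs $r=(r_1,\dots,r_n)$ put
\[
\sigma(r)=\{i\mid r_i=1\},\qquad N(r)=\sup_{x\in B_X}\sum_ir_i|f_i(x)|.
\]
If $x\in\Span\{y_j\mid j\in\sigma(r)\}$, then $f_i(x)=0$ whenever $r_i=-1$,
and so
\[
\sum_i|f_i(x)|=\sum_ir_i|f_i(x)|\le N(r)\|x\|.
\]
Proposition \ref{prop:key}, applied to $(y_j)_{j\in\sigma(r)}$, and
\eqref{eq:HS} now give $\sum_{i\in\sigma(r)}\lambda_i\le CN(r)$. We average
over $r$ and use Lemma \ref{lem:contr} and \eqref{eq:rg}:
\[
\frac12\sum_i\lambda_i\le C\,\bE N(r)\le C\,\bE\Big\|\sum_ir_if_i\Big\|
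\le C\sqrt{\pi/2}\,\Big\|\sum_jg_jx_j^*\Big\|_{L_2}.
\]
Since $\sqrt{2\pi}<3$, this proves \eqref{eq:cot}.

Inequality \eqref{eq:cot} says that $X^*$ is of Gaussian cotype 2, and it
remains to dualize. Suppose that $z_1,\dots,z_k\in B_X$ satisfy
$\sum_j|t_j|\le N\|\sum_jt_jz_j\|$ for all scalars $t_j$. Proposition
\ref{prop:key}, applied to the $z_j$ and functionals biorthogonal to them,
gives $k\le CN\sqrt k$. Thus $X$ does not contain the spaces $\ell_1^k$
uniformly, and \eqref{eq:K} holds for some $K$. For $\xi\in L_2(X^*)$ put
$x_j^*=\bE(g_j\xi)$. By \eqref{eq:cot} and \eqref{eq:K},
\[
\bE\,\xi\Big(\sum_jg_jx_j\Big)=\sum_jx_j^*(x_j)\le3CK\|\xi\|_{L_2}.
\]
Since $L_2(X^*)$ norms $L_2(X)$, we obtain $\|\sum_jg_jx_j\|_{L_2}\le3CK$.
By \eqref{eq:rg}, $X$ is of type 2.
\eproof

Together with Maurey's theorem \cite{M}, this shows that $\MEP$ and type 2
are equivalent.

\bremark
Pisier's theorem is not needed for any of the classes treated in
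\cite{CN2}. We saw directly from Proposition \ref{prop:key} that $X$ does
not contain the spaces $\ell_1^k$ uniformly, so $X$ is of finite cotype
\cite{MP}. Spaces of finite cotype with $\GL_2$, and subspaces of Banach
lattices of finite cotype, have $\GAP$ by \cite[Section 1]{CN1}. Hence, as
in \cite{CN2}, these cases already follow from Theorem \ref{thm:CN}.

\begin{thebibliography}{99}

\bibitem{CN1} P.G.\ Casazza and N.J.\ Nielsen, {\em A Gaussian average
property of Banach spaces}, Illinois J.\ Math.\ 41 (1997), 559--576;
arXiv:math/9602206.

\bibitem{CN2} P.G.\ Casazza and N.J.\ Nielsen, {\em The Maurey extension
property for Banach spaces with the Gordon--Lewis property and related
structures}, Studia Math.\ 155 (2003), 1--21. Theorem numbers refer to the
preprint arXiv:math/9910073.

\bibitem{DDS} W.J.\ Davis, D.W.\ Dean and I.\ Singer, {\em Complemented
subspaces and $\Lambda$ systems in Banach spaces}, Israel J.\ Math.\ 6
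(1968), 303--309.

\bibitem{D} A.\ Dvoretzky, {\em Some results on convex bodies and Banach
spaces}, Proc.\ Internat.\ Sympos.\ Linear Spaces, Jerusalem, 1961,
123--160.

\bibitem{GM} A.A.\ Giannopoulos and V.D.\ Milman, {\em Low $M^*$-estimates
on coordinate subspaces}, J.\ Funct.\ Anal.\ 147 (1997), 457--484;
arXiv:math/9605218.

\bibitem{LT} M.\ Ledoux and M.\ Talagrand, {\em Probability in Banach
Spaces}, Springer, 1991.

\bibitem{M} B.\ Maurey, {\em Un th\'eor\`eme de prolongement}, C.R.\ Acad.\
Sci.\ Paris S\'er.\ A 279 (1974), 329--332.

\bibitem{MP} B.\ Maurey and G.\ Pisier, {\em S\'eries de variables
al\'eatoires vectorielles ind\'ependantes et propri\'et\'es
g\'eom\'etriques des espaces de Banach}, Studia Math.\ 58 (1976), 45--90.

\bibitem{MiP} V.D.\ Milman and G.\ Pisier, {\em Banach spaces with a weak
cotype 2 property}, Israel J.\ Math.\ 54 (1986), 139--158.

\bibitem{P1} G.\ Pisier, {\em Holomorphic semi-groups and the geometry of
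Banach spaces}, Ann.\ of Math.\ 115 (1982), 375--392.

\bibitem{P2} G.\ Pisier, {\em The Volume of Convex Bodies and Banach Space
Geometry}, Cambridge University Press, 1989.

\end{thebibliography}
\end{document}
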